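\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\F}{\mathrm F}
\newcommand{\B}{\mathrm B}
\newcommand{\E}{\mathrm E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Sym}{Sym}

\title{Solvable and amenable groups of type $\F_n$:\\ the word problem and Day's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct, for every $n$, a solvable group of type $\F_n$ with unsolvable word problem. Its derived length is at most $5$. The case $n=2$ is due to Kharlampovich, and by work of Kropholler no such group is of type $\F_\infty$.

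We also show that every amenable contracting self-similar group embeds in an amenable group of type $\F_n$. Hence there are amenable groups of type $\F_n$ that are not elementary amenable, which extends Grigorchuk's theorem for $n=2$. Both families consist of mapping tori. The solvable family rests on a new criterion for type $\F_n$, which applies to groups that depend functorially on a vector space.
\end{abstract}

\tableofcontents

\section{Introduction}

A group is of type $\F_n$ if it has a classifying space with finitely many cells in each dimension up to $n$. Type $\F_2$ means finite presentability, and type $\F_\infty$ means type $\F_n$ for all $n$. For solvable groups, these two conditions lead to very different theories.

Kharlampovich constructed a finitely presented solvable group of derived length $3$ whose word problem is unsolvable \cite{Kha81}; see \cite{BGS86,KMS17} for later developments. On the other hand, Kropholler proved that solvable groups of type $\F_\infty$ are constructible \cite{Kro86,Kro93}. They are therefore residually finite \cite{BB76} and have solvable word problem. This leaves the question of whether type $\F_n$, for some finite $n$, already forces a solvable group to have solvable word problem. Many solvable groups of type $\F_n$ but not $\F_{n+1}$ are known \cite{Abe86,AB87,Bux04}, but the standard examples are metabelian or linear. To our knowledge, the question has been open for every $n\ge3$.

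Amenable groups present a similar gap. Day asked whether all of them are elementary amenable. Grigorchuk found a finitely generated counterexample \cite{Gri84}, and then a finitely presented one \cite{Gri98}. A finitely presented infinite simple amenable group has recently been announced \cite{OAI26b}. We know of no earlier counterexample that has been shown to be of type $\F_3$.

Without solvability or amenability, higher finiteness properties are no obstacle to such phenomena. There are finite aspherical complexes whose fundamental groups have unsolvable word problem \cite{CM99}. According to recent preprints, every countable group embeds in a group of type $\mathrm{FP}_n$ \cite{BM26}, and one group of type $\F_\infty$ contains all finitely presented groups \cite{OAI26a}. These statements, however, do not provide solvable or amenable overgroups.

In this article we close both gaps for all finite $n$. Our strategy has a parallel in the work of Bux, Hartmann and Quintanilha on $\Sigma$-sets of locally compact groups \cite[Sections 9--11]{BHQ}, which builds on that of Renz \cite{Ren88}. They single out one stage of a filtration, solve a family of filling problems that is compact modulo the group, and iterate the resulting equivariant move until every filling has been pushed into the desired region. A similar pattern appears in our constructions of discrete groups. In Section~\ref{sec:tori} the move is an endomorphism, and in Section~\ref{sec:transfer} it lowers the degree of a divisor. Most of our work goes into solving the filling problems.

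\subsection{Main results}

Our principal result is the following (Theorem~\ref{thm:wp} in the text).

\begin{mainthm}[The word problem]\label{A}
For every $n\ge2$ there is a solvable group of type $\F_n$ whose word problem is unsolvable. It has derived length at most $5$, and its commutator subgroup has finite exponent.
\end{mainthm}

By Kropholler's theorem, the finiteness assertion cannot be improved. We do not know whether derived length $3$ or $4$ can be achieved.

The group in Theorem~\ref{A} is the mapping torus of a \emph{non-injective} endomorphism $\sigma$ of a solvable group of type $\F_n$. Such a mapping torus is always of type $\F_n$, and we arrange that it is undecidable whether an element is killed by a power of $\sigma$. In this way we never have to analyze the identities among the relations that perform the computation.

A much shorter argument with mapping tori settles Day's problem in type $\F_n$ (see Theorem~\ref{thm:contracting}). We write $\mathcal H_m$ for Houghton's group on $m$ rays.

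\begin{mainthm}[Day's problem]\label{B}
Let $n\ge2$. Every contracting self-similar group $G$ embeds in a group of type $\F_n$ that is an ascending HNN extension of the permutational wreath product $G\wr\mathcal H_{n+1}$. In particular, there is an amenable group of type $\F_n$ that is not elementary amenable.
\end{mainthm}

We do not settle the corresponding question for type $\F_\infty$.

Theorem~\ref{A} depends on two general results about functors $N$ from $\FF_p$-vector spaces to groups. Informally, $N$ has \emph{$n$-arity at most $r$} if, given a basis of $V$, the group $N(V)$ has a classifying space in which each cell of dimension at most $n$ involves at most $r$ basis vectors (Definition~\ref{dfn:functor}). The first result turns this property into a finiteness property (Theorem~\ref{thm:transfer}).

\begin{mainthm}[From bounded arity to type $\F_n$]\label{C}
Given a prime $p$ and integers $r\ge n\ge1$, there are a metabelian group $\Gamma$ and an $\FF_p[x^{\pm1}]\Gamma$-module $M$ with the following properties.
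\begin{enumerate}
\item $M$ contains a copy of $\FF_p[x^{\pm1}]$ on which $\Gamma$ acts trivially.
\item If $N$ has $n$-arity at most $r$, and $N(V)$ is of type $\F_n$ for all finite-dimensional $V$, then $N(M)\rtimes\Gamma$ is of type $\F_n$.
\end{enumerate}
\end{mainthm}

The fixed vectors in item 1 will store the computation. The second result supplies functors to which the criterion applies (Theorem~\ref{thm:twist}). Here $C(V^*,A)$ is the group of locally constant functions on the dual of $V$, and $\Pol^d(V)$ is the group of polynomial functions $V^*\to\FF_p$ of degree at most $d$.

\begin{mainthm}[Polynomial twists]\label{D}
Let $\FF_p$ act on a finite solvable group $A$ of order prime to $p$. Suppose that the coinvariants of $H_i(A^m;\ZZ)$ vanish for $1\le i\le n$ and all $m$. Then the $n$-arity of $V\mapsto C(V^*,A)\rtimes\Pol^{np}(V)$ is bounded in terms of $n$ and $p$ alone.
\end{mainthm}

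Several ingredients have well-known antecedents. Coset posets are used as in the theory of higher generation of Abels and Holz \cite{AH93}. Proposition~\ref{prop:torus} adapts the Morse-theoretic treatment of solvable arithmetic groups over function fields \cite{Bux04}. The module $M$ imitates Abels's groups, which combine high finiteness with an infinitely generated center \cite{AB87}. The proof of Theorem~\ref{D} was suggested by the centrality arguments for Steinberg groups and by their presentations in \cite{KMc99}. Our undecidable problem is a variant of the domino snake problems \cite{EHM94}. Finally, the cell count in the proof of Theorem~\ref{B} is the one used for wreath products in \cite{BCK15,KM16}.

\subsection{Structure of the article}

Section~\ref{sec:prelim} recalls standard facts about finite skeleta. In Section~\ref{sec:tori} we discuss mapping tori and prove Theorem~\ref{B}.

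Section~\ref{sec:cubes} introduces cubes of groups and their arity. Theorems~\ref{C} and~\ref{D} are proved in Sections~\ref{sec:transfer} and~\ref{sec:twist}, respectively.

In Section~\ref{sec:wp} we apply each of these two theorems twice, in different characteristics, and deduce Theorem~\ref{A}.

\section{Preliminaries -- finite skeleta}\label{sec:prelim}

For a group $G$, let $\E G$ be the simplicial set of all tuples $(g_0,\dots,g_k)$ in $G$, and put $\B G:=G\backslash\E G$. We identify simplicial sets with their realizations, and posets with their order complexes. A space is \textbf{$n$-finite} if it is homotopy equivalent to a CW complex with finite $n$-skeleton. Homology has integer coefficients unless stated otherwise.

We use the following facts; see \cite[Chapters 6 and 7]{Geo08} and \cite{Bro87,Wal65}.
\begin{itemize}
\item[(F1)] An extension of a group $\Pi$ by a quotient $Q$ has a classifying space whose cells are the products of the cells of given classifying spaces for $\Pi$ and $Q$. In particular, type $\F_n$ is preserved by extensions.
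\item[(F2)] Let $G$ act on a CW complex $Y$ with finitely many orbits of cells in each dimension, and with cell stabilizers of type $\F_n$. Then $Y\times_G\E G$ is $n$-finite. If $Y$ is also $(n-1)$-connected, then $G$ is of type $\F_n$.
\item[(F3)] If $\B G$ is a homotopy retract of an $n$-finite space, then $G$ is of type $\F_n$.
\end{itemize}

We also need two facts about the homology of finite groups \cite[Chapters III, V and VII]{Bro82}.
\begin{itemize}
\item[(H1)] If $\Pi$ and $Q$ have coprime orders and $\Lambda$ is a $\ZZ$-free $Q$-module, then for $i\ge1$,
\[H_i(\Pi\rtimes Q;\Lambda)\cong H_i(Q;\Lambda)\oplus(H_i(\Pi)\otimes\Lambda)_Q.\]
\item[(H2)] If $V$ is an $\FF_q$-vector space, with $q$ an odd prime, then for $i\ge1$ the group $H_i(V)$ embeds naturally in $H_i(V;\FF_q)$. The latter is the sum, over $a+2b=i$, of the $a$-th exterior power of $V$ tensored with its $b$-th divided power. Thus a diagonalizable automorphism of $V$ acts diagonalizably on $H_i(V)$, and each eigenvalue is a product of between $1$ and $i$ of its eigenvalues on $V$.
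\end{itemize}

\section{Mapping tori}\label{sec:tori}

\subsection{Pushing into a fixed stage}

The \textbf{mapping torus} of an endomorphism $\sigma$ of a group $P$ is
\[P*_\sigma:=\langle P,t\mid tgt^{-1}=\sigma(g)\text{ for }g\in P\rangle.\]
We do not assume that $\sigma$ is injective. If $P_\infty$ is the direct limit of $P\xrightarrow{\sigma}P\xrightarrow{\sigma}\cdots$, then $P*_\sigma\cong P_\infty\rtimes\ZZ$. In particular, the kernel of $P\to P*_\sigma$ is $\bigcup_k\ker\sigma^k$.

\begin{lem}[Finiteness of mapping tori]\label{lem:torus}
Let $Z\subseteq\B P$ be an $n$-finite simplicial subset with $\sigma(Z)\subseteq Z$. Suppose that every simplex of $\B P$ is mapped into $Z$ by some power of $\sigma$. Then $P*_\sigma$ is of type $\F_n$. In particular, this holds whenever $P$ is of type $\F_n$.
\end{lem}
\begin{proof}
Form the topological mapping tori of $\sigma$ on $Z$ and on $\B P$. Their infinite cyclic covers are mapping telescopes, and so are equivalent to the direct limits of $Z$ and of $\B P$ along $\sigma$. By hypothesis, both limits equal $\B P_\infty$. Hence the inclusion of the first torus into the second is a homotopy equivalence of aspherical spaces. The first is $n$-finite, and the second has fundamental group $P*_\sigma$. For the last assertion, take $Z=\B P$.
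\end{proof}

\subsection{Contracting groups}

A \textbf{self-similar group} $G$ comes with an embedding $\psi\colon G\to G^d\rtimes\Sym(d)$. The $d$ coordinates of $\psi(g)$ are the sections of $g$ at depth $1$, their sections are the sections at depth $2$, and so on. The group is \textbf{contracting} if some finite set contains, for each $g$, all sections of $g$ at sufficiently large depth. The smallest such set $\mathcal N$ contains $1$ and is closed under inverses and sections \cite{Nek05}.

Let $\Omega:=\{1,\dots,m\}\times\NN$. Houghton's group $\mathcal H_m$ consists of the permutations of $\Omega$ that act as a translation on each ray outside a finite set. It is locally finite-by-abelian, and it is of type $\F_{m-1}$ \cite{Bro87}. It contains all finitary permutations, and the pointwise stabilizer of a finite set is isomorphic to $\mathcal H_m$.

\begin{thm}[Contracting groups]\label{thm:contracting}
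Let $G$ be contracting, let $n\ge2$, and put $\mathcal H:=\mathcal H_{n+1}$. Then $P:=G^{(\Omega)}\rtimes\mathcal H$ has an injective endomorphism $\sigma$ such that $P*_\sigma$ is of type $\F_n$.
\end{thm}
\begin{proof}
Identify $\Omega\times\{0,\dots,d-1\}$ with $\Omega$ by $((i,k),a)\mapsto(i,dk+a)$. Then $\Sym(d)^{(\Omega)}\rtimes\mathcal H$ becomes a subgroup of $\mathcal H$. Applying $\psi$ in each coordinate therefore gives an embedding
\[\sigma\colon P\longrightarrow(G^d\rtimes\Sym(d))^{(\Omega)}\rtimes\mathcal H\le P.\]

Let $Z\subseteq\B P$ consist of the classes of those tuples $(g_0,\dots,g_k)$ for which all $G$-coordinates of all $g_i^{-1}g_j$ lie in $\mathcal N$. The $G$-coordinates of $\sigma^s(g)$ are the sections at depth $s$ of the $G$-coordinates of $g$. So $\sigma(Z)\subseteq Z$, and every simplex eventually enters $Z$.

Let $Y\subseteq\B G$ be defined by the condition $g_i^{-1}g_j\in\mathcal N$. It has one vertex and finitely many simplices in each dimension. We have $Z=Y^{(\Omega)}\times_{\mathcal H}\E\mathcal H$, where $Y^{(\Omega)}$ is the union of the finite subproducts of $Y^\Omega$. In the product cell structure, a $k$-cell of $Y^{(\Omega)}$ involves at most $k$ coordinates. Hence there are finitely many orbits of $k$-cells, and their stabilizers are finite extensions of copies of $\mathcal H$. By (F2) the space $Z$ is $n$-finite, and Lemma~\ref{lem:torus} applies.
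\end{proof}

If $G$ is amenable, then so are $P$ and $P*_\sigma$. The first Grigorchuk group is contracting and amenable, but not elementary amenable \cite{Gri84,Nek05}. Since elementary amenability passes to subgroups, Theorem~\ref{B} follows.

\section{Cubes of groups}\label{sec:cubes}

\subsection{Models and arity}

Let $I$ be a finite set. An \textbf{$I$-cube} $G$ is a family of subgroups $G_J\le G_I$, indexed by the subsets $J\subseteq I$ and increasing with $J$. For $K\subseteq I$, the \textbf{face} $G|_K$ is the $K$-cube $(G_J)_{J\subseteq K}$.

\begin{dfn}
A \textbf{model} for $G$ is a CW complex $Y$ with one vertex, together with a subset of $I$ for each cell, called its \textbf{support}. We require that the cells with support in $J$ form a subcomplex $Y_J$, and that the $Y_J$ be classifying spaces for the $G_J$, compatibly with the inclusions.

We say that $G$ has \textbf{$n$-arity at most $r$} if it has a model in which every cell of dimension at most $n$ has support of size at most $r$.
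\end{dfn}

Put $\partial Y:=\bigcup_{J\subsetneq I}Y_J$. This is the homotopy colimit of the $\B G_J$ with $J\subsetneq I$. Its preimage in the universal cover of $Y$ is therefore homotopy equivalent to the \textbf{coset poset}
\[\Delta(G):=\{(J,gG_J)\mid J\subsetneq I,\ g\in G_I\},\]
ordered by inclusion in both entries. We call $G$ \textbf{$n$-connected} if the pair $(Y,\partial Y)$ is $n$-connected, or equivalently if $\Delta(G)$ is $(n-1)$-connected. For example, being $1$-connected means that the $G_J$ with $J\subsetneq I$ generate $G_I$.

\begin{lem}[Arity via faces]\label{lem:faces}
A cube has $n$-arity at most $r$ if and only if all its faces $G|_K$ with $|K|>r$ are $n$-connected.
\end{lem}
\begin{proof}
($\Rightarrow$) For $|K|>r$, every cell of $Y_K$ outside $\partial Y_K$ has dimension greater than $n$.

($\Leftarrow$) Construct the $Y_K$ by induction on $|K|$, attaching cells with support $K$ to $\partial Y_K$ until the map to $\B G_K$ is an equivalence. If this map is $n$-connected to begin with, only cells of dimension greater than $n$ are needed.
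\end{proof}

\begin{lem}[Operations on cubes]\label{lem:ops}
\
\begin{enumerate}
\item Let $G$ be an $I$-cube of $n$-arity at most $r$. Assign to each $i\in I$ a subset $S_i$ of a finite set $I'$, with $|S_i|\le s$. Then the $I'$-cube $J\mapsto G_{\{i\mid S_i\subseteq J\}}$ has $n$-arity at most $rs$.
\item A direct product of any finite number of $I$-cubes of $n$-arity at most $r$ has $n$-arity at most $nr$.
\item Having $n$-arity at most $r$ is preserved by directed unions of $I$-cubes. It is also preserved by passing from $(G_J)$ to $(G_J\rtimes Q)$, where $Q$ is a fixed group acting on the cube.
\item Suppose that $G_J=\Pi_J\rtimes Q_J$ for cubes $\Pi,Q$ with models $Y^\Pi,Y^Q$. Then $G$ has a model containing $Y^\Pi$ whose cells are the products $e\times e'$ of cells of $Y^\Pi$ and $Y^Q$. The support of $e\times e'$ is the union of the two supports.
\end{enumerate}
\end{lem}
\begin{proof}
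(1) Replace each support $S$ by $\bigcup_{i\in S}S_i$.

(2) Take the product of the models. A cell of dimension at most $n$ has at most $n$ factors that are not vertices.

(3) Coset posets commute with direct limits, and adjoining $Q$ does not change them. Now apply Lemma~\ref{lem:faces}.

(4) This is the construction behind (F1). The spaces $\B\Pi_J\times_{Q_J}\widetilde{Y^Q_J}$ are compatible classifying spaces for the $G_J$, and they are bundles over the $Y^Q_J$. Let $e'$ be an $i$-cell with support $S$. A lift of its characteristic map to $\widetilde{Y^Q_S}$ trivializes the bundles over it simultaneously for all $J\supseteq S$. So the total spaces arise by attaching, for each $e'$, the family $(D^i\times\B\Pi_J)_{J\supseteq S}$. Replace $\B\Pi_J$ by $Y^\Pi_J$. Then make the attaching map of each $e\times e'$ cellular, one cell at a time, inside the subcomplex determined by its support.
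\end{proof}

One case of item 2 will occur repeatedly. Suppose that a finite $\FF_p$-vector space has a basis whose members are assigned subsets of $I$ of size at most $d$. Let $Q_J$ be spanned by the members whose subset lies in $J$. Then $Q$ has $n$-arity at most $nd$.

\subsection{The defect}

For a cube $G$ with model $Y$, define the $G_I$-module
\[\Def_k(G):=H_k(Y,\partial Y;\ZZ G_I)\cong\widetilde H_{k-1}(\Delta(G)).\]
It is functorial for all homomorphisms of cubes. If $G$ is $(k-1)$-connected, then for every $G_I$-module $\Lambda$ we have
\begin{equation}\label{eq:coeff}
H_k(Y,\partial Y;\Lambda)\cong\Lambda\otimes_{G_I}\Def_k(G).
\end{equation}

By the Hurewicz theorem, for $k\ge3$ a $(k-1)$-connected cube is $k$-connected if and only if $\Def_k(G)=0$. For $k=2$, write $\overline G:=\pi_1(\partial Y)$, which is the colimit of the $G_J$ with $J\subsetneq I$. A $1$-connected cube is $2$-connected if and only if the kernel of $\overline G\to G_I$ is trivial, and $\Def_2(G)$ is the abelianization of this kernel.

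\section{From bounded arity to type $\F_n$}\label{sec:transfer}

\begin{dfn}\label{dfn:functor}
A \textbf{group functor over $\FF_p$} is a functor $N$ from $\FF_p$-vector spaces with injective linear maps to groups with injective homomorphisms, which preserves directed unions. It has \textbf{$n$-arity at most $r$} if the cube $J\mapsto N(\FF_p^J)$ has $n$-arity at most $r$ for every finite index set $I$. It is \textbf{$(n,r)$-admissible} if, in addition, $N(V)$ is of type $\F_n$ for all finite-dimensional $V$.
\end{dfn}

If $N$ is $(n,r)$-admissible, then so is $V\mapsto N(V^m)$, by Lemma~\ref{lem:ops}~(1).

\begin{lem}[Direct sums]\label{lem:sums}
Let $N$ have $n$-arity at most $r$, and let $V=V_0\oplus\bigoplus_{i\in I}V_i$ with $r<|I|<\infty$. Then the cube $J\mapsto N(V_0\oplus\bigoplus_{i\in J}V_i)$ is $n$-connected.
\end{lem}
\begin{proof}
If $V$ is finite-dimensional, choose bases of the summands. Lemma~\ref{lem:ops}~(1) with $s=1$ shows that the cube has $n$-arity at most $r$. By Lemma~\ref{lem:ops}~(3), this remains true for arbitrary $V$. Now apply Lemma~\ref{lem:faces}.
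\end{proof}

\begin{setup}\label{setup:ring}
Fix a prime $p$ and integers $r\ge n\ge1$. Choose a finite field $\KK$ of characteristic $p$ with $|\KK|\ge r$, and an integer $e$ with $2^e>r$.
\begin{itemize}
\item Let $R:=\KK[x,(x-c)^{-1}:c\in\KK]$ and $T:=R^\times$. Write $R(i)$ for $R$ with $\tau\in T$ acting as multiplication by $\tau^i$.
\item Let $M_k$ be the $R$-module of polynomials in $y_1,\dots,y_{ke}$ that have degree at most $1$ in each variable.
\item Let $\Gamma_k\cong(R\rtimes T)^{ke}$ be the group of substitutions $y_i\mapsto\tau_iy_i+\beta_i$, where $\tau_i\in T$ and $\beta_i\in R$.
\end{itemize}
\end{setup}

The group $\Gamma_k$ is metabelian. It acts $R$-linearly on $M_k$ and fixes the constant polynomials $R\supseteq\FF_p[x^{\pm1}]$. Theorem~\ref{C} is therefore the case $k=n$ of the following statement.

\begin{thm}[The criterion]\label{thm:transfer}
If $N$ is $(n,r)$-admissible, then $N(M_k)\rtimes\Gamma_k$ is of type $\F_k$ for $0\le k\le n$.
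\end{thm}

We first treat modules on which $T$ acts with positive weights.

\begin{prop}[Lowering the degree]\label{prop:torus}
Let $N$ be $(n,r)$-admissible, and let $V=R(i_1)\oplus\dots\oplus R(i_m)$ with all $i_j\ge1$. Then $N(V)\rtimes T$ is of type $\F_n$.
\end{prop}
\begin{proof}
Let $S:=\mathbb P^1(\KK)$, so that $|S|>r$. For a divisor $D\in\ZZ^S$, let $L(D)\subseteq R$ be the space of rational functions with poles bounded by $D$. If $\deg D\ge0$, it has dimension $\deg D+1$ over $\KK$. Put $V_D:=\bigoplus_jL(i_jD)$. These finite-dimensional spaces exhaust $V$, and $\tau V_D=V_{D-\operatorname{div}\tau}$. The map $\operatorname{div}\colon T\to\ZZ^S$ has finite kernel, and its image consists of all divisors of degree $0$.

The group $N(V)\rtimes T$ acts on the poset
\[\mathcal P:=\{(D,gN(V_D))\mid\deg D\ge0,\ g\in N(V)\},\]
ordered by $\le$ in the first entry and by inclusion in the second. This poset is directed, hence contractible. Let $\mathcal P_h$ be the invariant subposet where $\deg D\le h$. A chain is determined by its least element and its divisors. So $\mathcal P_h$ has finitely many orbits of simplices, and their stabilizers are finite extensions of groups isomorphic to some $N(V_D)$. By (F2), it suffices to show that $\mathcal P_{|S|}$ is $(n-1)$-connected.

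We obtain $\mathcal P_h$ from $\mathcal P_{h-1}$ by coning off the lower link of each vertex of degree $h$. It is thus enough to prove that these links are $(n-1)$-connected for $h>|S|$. Up to the action, the vertex is $(D,N(V_D))$. Write $\one_J$ for the sum of the points of $J\subseteq S$, and put $D_0:=D-\one_S$. Replacing each $D'<D$ by $\max(D',D_0)$, and enlarging cosets accordingly, is an increasing order-preserving retraction of the link. The link is therefore homotopy equivalent to the image, which is the coset poset of the $S$-cube $J\mapsto N(V_{D_0+\one_J})$.

For $s\in S$, choose a complement $V_s$ of $V_{D_0}$ in $V_{D_0+s}$. The sum of $V_{D_0}$ and the $V_s$ is direct, as one sees by comparing pole orders. Counting dimensions gives $V_{D_0+\one_J}=V_{D_0}\oplus\bigoplus_{s\in J}V_s$. So the cube is $n$-connected by Lemma~\ref{lem:sums}.
\end{proof}

The functor $N(V)=V$ has $n$-arity at most $n\le r$. Hence $R\rtimes T$ and all the groups $\Gamma_k$ are of type $\F_n$.

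\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
We use induction on $k$, for all $(n,r)$-admissible functors at once. For $k=0$ there is nothing to prove. Let $k<n$, and regard $M_{k+1}$ as the space of polynomials in the last $e$ variables, of degree at most $1$ in each, with coefficients in $M_k$. Put
\[P:=N(M_{k+1})\rtimes\Gamma_{k+1},\qquad I:=\{0,1\}^e\subseteq R^e.\]
Interpolation gives a $\Gamma_k$-invariant decomposition $M_{k+1}=\bigoplus_{u\in I}M_k\delta_u$, where $\delta_u$ has value $1$ at $u$ and vanishes on the rest of $I$. The $I$-cube
\[G_J:=N\Big(\bigoplus_{u\in J}M_k\delta_u\Big)\rtimes\Gamma_k\]
is $n$-connected by Lemma~\ref{lem:sums}, since $\Gamma_k$ does not affect the coset poset. Each $G_J$ is of type $\F_k$, by the induction hypothesis for $V\mapsto N(V^{|J|})$. Write $G^u:=G_{I\setminus\{u\}}$.

We claim that, up to homotopy, $\B P$ arises from $\bigsqcup_u\B G^u$ by attaching cells, only finitely many of which have dimension at most $k+1$. There are three stages.
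\begin{itemize}
\item The homotopy colimit of the $\B G_J$ with $J\subsetneq I$ is obtained by attaching $D^i\times\B G_J$ along $\partial D^i\times\B G_J$, for each $J$ with $i:=|I\setminus J|-1\ge1$.
\item From it we obtain $\B G_I$ by attaching cells of dimension greater than $n$.
\item Since $P=G_I\rtimes\Gamma_1$, we reach $\B P$ by attaching a copy of $D^i\times\B G_I$ for each cell of dimension $i\ge1$ in a classifying space for $\Gamma_1$.
\end{itemize}
The claim follows because all $\B G_J$ are $k$-finite, $\Gamma_1$ is of type $\F_n$, and $k+1\le n$.

The space $\bigoplus_{u'\ne u}M_k\delta_{u'}$ consists of the polynomials that vanish at $u$. Let $T_u\cong T$ be the group of homotheties with center $u$ in the last $e$ variables. It commutes with $\Gamma_k$. Expanding polynomials around $u$ shows that this space is a finite sum of $T_u$-modules $R(i)$ with $i\ge1$. By Proposition~\ref{prop:torus} and (F1), the subgroup $Q^u:=G^u\rtimes T_u$ of $P$ is of type $\F_n$.

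Let $Z$ be the homotopy pushout of $\B P\leftarrow\bigsqcup_u\B G^u\to\bigsqcup_u\B Q^u$. By the claim, $Z$ is $(k+1)$-finite. The inclusions $Q^u\le P$ define a retraction $Z\to\B P$. So $P$ is of type $\F_{k+1}$ by (F3).
\end{proof}

\section{Polynomial twists}\label{sec:twist}

Let $V$ be an $\FF_p$-vector space, with profinite dual $V^*$. We regard elements of $V$ as functions on $V^*$, and let $\Pol^d(V)$ be the span of the products of at most $d$ of them. Given a group $A$ with an automorphism $z$ such that $z^p=1$, we obtain a group functor
\[W^d_A(V):=C(V^*,A)\rtimes\Pol^d(V),\qquad(f\cdot w)(\xi):=z^{f(\xi)}(w(\xi)).\]

\begin{dfn}
The pair $(A,z)$ is \textbf{$n$-unbalanced at $p$} if $A$ is finite and solvable, $p$ does not divide $|A|$, and the $z$-coinvariants of $H_i(A^m)$ vanish for $1\le i\le n$ and all $m\ge1$.
\end{dfn}

\begin{thm}[Arity of polynomial twists]\label{thm:twist}
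Let $k\ge1$ and $d\ge kp$. There is $r=r(k,d,p)$ such that $W^d_A$ has $k$-arity at most $r$ whenever $(A,z)$ is $k$-unbalanced at $p$.
\end{thm}

The proof cuts $V^*$ into $p$ parallel slices. The first nonzero defect is generated by classes that live on single slices. Each such class can be traded for classes on the other slices, and this forces $C(V^*,A)$ to act trivially on the defect. After that, ordinary homology shows that the defect vanishes.

\begin{proof}
For a finite set $I$, consider the cube $N_J:=W^d_A(\FF_p^J)$. Denote the coordinate functions by $x_i$, for $i\in I$. The reduced monomials of degree at most $d$, meaning those with all exponents less than $p$, form a basis of $\Pol^d(\FF_p^I)$. By Lemma~\ref{lem:faces}, we must show that $N$ is $k$-connected once $|I|$ is large in terms of $k,d,p$. We use induction on $k$.

Let $k=1$. The solvable group $A/[A,z]$ has trivial abelianization, so $A=[A,z]$. Let $N'$ be the subgroup generated by the $N_J$ with $|J|\le d$. It contains $\Pol^d(\FF_p^I)$ and the constant functions with values in $A$. Suppose that it contains all functions that are constant on a set $E$ and trivial elsewhere. The indicator of $\{x_i=a\}$ has degree $p-1\le d$, and taking commutators with it gives the same statement for $E\cap\{x_i=a\}$. Repeating this, we reach all functions supported at one point. So $N'=N_I$, and $r=d$ works.

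Now let $k\ge2$, and write $I=K\sqcup\{j\}$. By induction, both $W^d_A$ and $W^{d-p}_A$ have $(k-1)$-arity at most some $r_0=r_0(k,d,p)$. Assume that $|K|>k(r_0+d)$, and define three $K$-cubes by
\[L_J:=W_A^{d-p}(\FF_p^J),\qquad\Pi_J:=\prod_{a\in\FF_p}L_J,\qquad G_J:=N_{J\cup\{j\}}.\]
We embed $\Pi_J$ in $G_J$ by placing the $a$-th factor on the slice $\{x_j=a\}$. This is possible because the indicator of a slice has degree $p-1$. Write $\iota_a\colon L\to\Pi\le G$ for the inclusion of the $a$-th factor. Note that the diagonal embedding $L\to G$ factors through the face $N|_K$.

The polynomials in $\Pi_J$ are spanned by the reduced monomials that have degree at most $d-p$ in the variables from $J$. Hence $G_J=\Pi_J\rtimes Q_J$, where $Q_J$ is spanned by the remaining reduced monomials of degree at most $d$.

\smallskip
\emph{Step 1: The defect comes from single slices.} Choose a model $Y^L$ for $L$ whose cells of dimension less than $k$ have supports of size at most $r_0$. Give $\Pi$ the product model, and give $G$ the model from Lemma~\ref{lem:ops}~(4). Recall that $Q$ has $k$-arity at most $kd$. By our assumption on $|K|$, in both models
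\begin{equation}\label{eq:cells}
\parbox{0.8\linewidth}{every cell of dimension at most $k$ with support $K$ is a $k$-cell in one of the $p$ copies of $Y^L$.}
\end{equation}
So the modules $\Def_k(\Pi)$ and $\Def_k(G)$ are generated by the classes $\iota_a(h)$, with $a\in\FF_p$ and $h\in\Def_k(L)$.

Let $e$ be a $k$-cell with support $K$ in the $a$-th copy of $Y^L$. Let $e'$ be an edge in another copy, representing an element $g$. The boundary of $e\times e'$ is $\pm(g-1)e+\partial e\times e'$, and the cells in the last term have supports of size at most $2r_0<|K|$. Consequently,
\begin{equation}\label{eq:fix}
\text{for $b\ne a$, the $b$-th factor of $\Pi_K$ fixes $\iota_a(h)$.}
\end{equation}
It follows that $\sum_a\iota_a\colon\Def_k(L)^p\to\Def_k(\Pi)$ is surjective. The projections to the factors give a left inverse, so this map is bijective. In particular, the diagonal embedding sends $h$ to $\sum_a\iota_a(h)$.

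\smallskip
\emph{Step 2: $\Pi_K$ acts trivially on $\Def_k(N)$.} Let $Y$ be a model for $N$, and put $Y':=\bigcup_{J\subsetneq K}Y_{J\cup\{j\}}$. Then $\partial Y=Y'\cup Y_K$ and $Y'\cap Y_K=\partial Y_K$, and the pair $(Y,Y')$ computes the defects of $G$. Since $N|_K$ is $(k-1)$-connected, the triple $(Y,\partial Y,Y')$ gives an exact sequence
\[H_k(Y_K,\partial Y_K;\ZZ N_I)\to\Def_k(G)\to\Def_k(N)\to0.\]
Thus the classes $\iota_a(h)$ generate $\Def_k(N)$ as a module. The diagonal embedding factors through $N|_K$, so in $\Def_k(N)$ we have
\[\iota_a(h)=-\sum_{b\ne a}\iota_b(h).\]
By \eqref{eq:fix}, the right side is fixed by the $a$-th factor of $\Pi_K$, and the left side by all the other factors. Since $\Pi_K$ is normal in $N_I$ and fixes a set of module generators, it acts trivially.

\smallskip
\emph{Step 3: $\Def_k(N)=0$.} Write $D_J:=\Pol^d(\FF_p^J)$, let $D_\emptyset\cong\FF_p$ be the constants, and put $\Lambda:=\ZZ[D_I/D_\emptyset]$. The kernel of $N_I\to D_I/D_\emptyset$ lies in $\Pi_K$. By Step 2 and \eqref{eq:coeff},
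\[\Def_k(N)\cong H_k(Y,\partial Y;\Lambda).\]
The group $D_\emptyset$ acts trivially on $\Lambda$, and it acts through $z$ on the normal subgroup $A^{p^{|J|}}$ of $N_J$. By (H1) and the hypothesis on $(A,z)$, the split surjection $N_J\to D_J$ is an isomorphism on $H_i(-;\Lambda)$ for all $i\le k$ and all $J$. Therefore $H_k(Y,\partial Y;\Lambda)$ equals the corresponding group for the cube $D$. That group vanishes, because $D$ has $k$-arity at most $kd<|I|$. This completes the proof for $k\ge3$.

\smallskip
\emph{Step 4: The case $k=2$.} By Step 3, the kernel $\mathcal K$ of $\overline N\to N_I$ is perfect. We show that it is also abelian.

The map $\overline G=\pi_1(Y')\to\overline N$ is onto, since $N|_K$ is $1$-connected. By \eqref{eq:cells}, $\mathcal K$ is therefore normally generated by the elements $\iota_a(h)$ with $h\in\ker(\overline L\to L_K)$.

The groups $\overline L$ and $\overline G$ are generated by the $L_J$ and the $G_J$, respectively, with $|J|\le r_0$. Any two such sets $J$ lie in a common proper subset of $K$. Hence the subgroups $\iota_a(\overline L)$ of $\overline N$ commute pairwise and generate a normal subgroup $\Pi'$, and the diagonal map is $h\mapsto\prod_a\iota_a(h)$.

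The diagonal map $\overline L\to\overline N$ factors through $N_K$. So $\prod_a\iota_a(h)=1$ whenever $h\in\ker(\overline L\to L_K)$, and each $\iota_a(h)$ is then central in $\Pi'$. The center of $\Pi'$ is normal in $\overline N$, so it contains $\mathcal K$. Thus $\mathcal K$ is abelian, and hence trivial.
\end{proof}

\section{The word problem}\label{sec:wp}

We first describe an undecidable problem about walks in the plane. We then build a solvable group of type $\F_n$ with an endomorphism that performs one step of the walk.

\subsection{A walker in the plane}

Fix a Turing machine with undecidable halting problem, and encode it as a cellular automaton in the usual way. This gives a finite alphabet $\Sigma$, a rule $\rho\colon\Sigma^3\to\Sigma$, and a symbol $\mathsf h$ that is produced exactly when the machine halts. We include an extra symbol $\#$, which is read as a blank and is replaced by an ordinary symbol as soon as it has a neighbor other than $\#$. Thus $\rho(a,b,c)=\#$ if and only if $a=b=c=\#$.

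Given a word $u=u_0\cdots u_m$ in $\Sigma\setminus\{\#,\mathsf h\}$, define $s_u\colon\ZZ\times\NN\to\Sigma$ as follows. Row $0$ carries $u$ on $[0,m]$ and $\#$ elsewhere, and
\[s_u(i,j)=\rho\big(s_u(i-1,j-1),\,s_u(i,j-1),\,s_u(i+1,j-1)\big)\quad\text{for }j\ge1.\]
Row $j$ differs from $\#$ exactly on $[-j,m+j]$. It is undecidable, given $u$, whether $\mathsf h$ occurs in $s_u$.

A \textbf{scenery} is a function $s$ from $\ZZ^2$ to a fixed finite set containing $\Sigma$. A \textbf{walker} has a position $(i,j)$ and a heading $\epsilon=\pm1$. It fails unless both of the following tests are passed.
\begin{itemize}
\item[(T1)] The three symbols at $(i-1,j-1),(i,j-1),(i+1,j-1)$ lie in $\Sigma$, their image under $\rho$ is $s(i,j)$, and $s(i,j)\ne\mathsf h$.
\item[(T2)] If $s(i,j)=\#$, then $s(i+a\epsilon,j)=s(i+a\epsilon,j+1)=\#$ for $a=1,2,3$.
\end{itemize}
If $s(i,j)\ne\#$, it then \textbf{steps} to $(i+\epsilon,j)$. Otherwise it \textbf{turns}, which means that it moves to $(i,j+1)$ and reverses its heading.

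Call a scenery \textbf{$u$-initial} if it agrees with $s_u$ on $[-4,m+4]\times\{0,1\}$.

\begin{lem}[Endless walks]\label{lem:walker}
Start the walker at $(-1,1)$ with heading $+1$. There is a $u$-initial scenery on which it never fails if and only if $\mathsf h$ does not occur in $s_u$.
\end{lem}
\begin{proof}
($\Leftarrow$) Any extension of $s_u$ to $\ZZ^2$ is such a scenery.

($\Rightarrow$) We show the following by induction on $j\ge1$. The walker enters row $j$ at an endpoint of $[-j,m+j]$, heading inward. Moreover, $s$ agrees with $s_u$ on the three cells behind it, and on $[-j-2,m+j+2]$ in row $j-1$.

This holds for $j=1$. If it holds for $j$, then (T1) forces $s=s_u$ along the path in row $j$, up to and including the first $\#$ beyond the other endpoint. The walker turns there, and (T2) supplies the remaining cells required for $j+1$.

So the walker visits every cell of $s_u$ above row $0$ that does not carry $\#$, and finds the correct symbol there. By (T1), none of these symbols is $\mathsf h$.
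\end{proof}

\subsection{The group}

\begin{setup}
Fix $n\ge2$, and choose the following data.
\begin{itemize}
\item A prime $p>\max\{n,4\}$.
\item A prime $\ell\equiv1\pmod p$ with $\ell\ge|\Sigma|$, and an element $\omega\in\FF_\ell^\times$ of order $p$, such that no sum of between $1$ and $n$ powers of $\omega$ is zero (repetitions allowed).
\item A prime $q\equiv1\pmod\ell$, and an element $\zeta\in\FF_q^\times$ of order $\ell$.
\end{itemize}
Let $\Theta:=\langle z,z'\mid z^p=z'^\ell=1,\ zz'z^{-1}=z'^\omega\rangle$. Let $A_0\cong\FF_q^p$ be the $\Theta$-module induced from the character $z'\mapsto\zeta$.
\end{setup}

Such primes exist by Dirichlet's theorem. Indeed, a sum of $j<p$ complex $p$-th roots of unity is nonzero for $j\ge1$, since it is congruent to $j$ modulo the prime above $p$. It suffices to take $\ell$ larger than the absolute values of the norms of these finitely many sums.

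The eigenvalues of $z'$ on $A_0$ are the elements $\zeta^{\omega^i}$. By (H2) and the choice of $\ell$, the pair $(A_0,z')$ is $n$-unbalanced at $\ell$. Define a group functor over $\FF_\ell$ by
\[A(V'):=W_{A_0}^{n\ell}(V'\otimes V').\]
Its $n$-arity is bounded, by Theorem~\ref{thm:twist} and Lemma~\ref{lem:ops}~(1) with $s=2$. The elements of $A(V')$ are functions with values in $A_0\rtimes\langle z'\rangle$. So $z$ acts on $A(V')$ pointwise, naturally in $V'$, and it multiplies polynomials by $\omega$.

\begin{lem}[The second layer]\label{lem:second}
For finite-dimensional $V'$, the pair $(A(V'),z)$ is $n$-unbalanced at $p$.
\end{lem}
\begin{proof}
The group $A(V')$ is finite and solvable, and its order involves only $q$ and $\ell$. A power $A(V')^m$ has the form $A_0^{m'}\rtimes D$, where $D$ is an $\FF_\ell$-vector space containing an element that acts as $z'$ on every factor $A_0$. By (H1), we have $H_i(A(V')^m)\cong H_i(D)$ for $i\le n$. By (H2), the eigenvalues of $z$ on $H_i(D)$ are among $\omega,\dots,\omega^i$. These differ from $1$ for $1\le i\le n<p$.
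\end{proof}

By Theorem~\ref{thm:twist}, there is one integer $r\ge n$ such that $W^{np}_{A(V')}$ is $(n,r)$-admissible for every finite-dimensional $V'$. Let $M:=M_n$ and $\Gamma:=\Gamma_n$ be given by Setup~\ref{setup:ring} for $p$ and this $r$. By Theorem~\ref{thm:transfer}, the group
\[N(V'):=C(M^*,A(V'))\rtimes\big(\Pol^{np}(M)\rtimes\Gamma\big)\]
is of type $\F_n$ for all finite-dimensional $V'$.

Now $N$ is a group functor over $\FF_\ell$. Since $C(M^*,A(-))$ is a directed union of finite direct powers of $A(-)$, the $n$-arity of $N$ is bounded, by Lemma~\ref{lem:ops}~(2) and~(3). We may therefore apply Theorem~\ref{thm:transfer} again, in characteristic $\ell$. It provides a module $M'$ and a metabelian group $\Gamma'$ such that
\[P:=N(M')\rtimes\Gamma'\quad\text{is of type }\F_n.\]

Let us describe $P$ explicitly. Put $X:=M^*\times(M'\otimes M')^*$. Let $P_0$ be the group of locally constant functions
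\[X\to A_0\rtimes\Theta,\qquad(\xi,\eta)\mapsto w(\xi,\eta)\,z'^{\,f'(\xi,\eta)}z^{f(\xi)},\]
where $w\in C(X,A_0)$ is arbitrary, $f'(\xi,-)\in\Pol^{n\ell}(M'\otimes M')$ for each $\xi$, and $f\in\Pol^{np}(M)$. Then
\[P=P_0\rtimes(\Gamma\times\Gamma').\]
The group $P_0$ has finite exponent and derived length at most $3$.

\subsection{The endomorphism}

Identify $\Sigma$ with a subset of $\FF_\ell$. An \textbf{instruction} consists of a heading and one of the words ``step'' and ``turn''. We identify the four instructions with elements of $\FF_p$. Let $v\colon\FF_p\to\ZZ^2$ send each instruction to the displacement it causes, and all other elements to $0$.

Both $M$ and $M'$ contain the elements $x^i$, for $i\in\ZZ$, as constant polynomials. So a point $(\xi,\eta)\in X$ determines a sequence and a scenery,
\[c_k:=\xi(x^k)\in\FF_p,\qquad s(i,j):=\eta(x^i\otimes x^j)\in\FF_\ell.\]
These are continuous functions on $X$. They are invariant under $\Gamma\times\Gamma'$, because the constant polynomials are fixed. By linear independence, every pair $(c,s)$ occurs.

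For $(i,j)\in\ZZ^2$, let $x^{(i,j)}$ denote multiplication by $x^i\otimes x^j$ on $M'\otimes M'$. Define a homeomorphism of $X$ by
\[\beta(\xi,\eta):=\big(\xi\circ x,\ \eta\circ x^{v(c_0)}\big).\]
It commutes with $\Gamma\times\Gamma'$. It shifts the sequence $c$ by one place, and moves the origin of the scenery by $v(c_0)$. Since $\beta$ is linear in $\xi$, and linear in $\eta$ for each fixed $\xi$, the map $g\mapsto g\circ\beta^{-1}$ is an automorphism of $P_0$. Extend it by the identity on $\Gamma\times\Gamma'$ to an automorphism $\beta_*$ of $P$.

Let $U\subseteq X$ be the set of points with the following properties. Both $c_0$ and $c_1$ are instructions. A walker at the origin of $s$, with the heading of $c_0$, passes both tests, makes the move named by $c_0$, and then has the heading of $c_1$. This set is clopen and invariant under $\Gamma\times\Gamma'$. Multiplication by its indicator $1_U$ is therefore an endomorphism of the $P$-module $C(X,A_0)$. As $P$ splits over this module, we obtain an endomorphism $\mu$ of $P$ that replaces $w$ by $1_Uw$ and leaves all other components unchanged. Put
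\[\sigma:=\beta_*\circ\mu.\]

\begin{thm}[The word problem]\label{thm:wp}
The group $H:=P*_\sigma$ is of type $\F_n$ and has unsolvable word problem. It is solvable of derived length at most $5$, and $[H,H]$ has finite exponent.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:torus}, $H$ is of type $\F_n$. Since $\sigma$ preserves $P_0$ and is the identity on $\Gamma\times\Gamma'$, the group $H$ has a normal subgroup that is a direct limit of copies of $P_0$, with quotient $\Gamma\times\Gamma'\times\ZZ$. This quotient is metabelian, and its commutator subgroup has finite exponent. The last sentence of the theorem follows.

For a word $u$, let $E_u\subseteq X$ be the clopen set where $c_0$ is an instruction with heading $+1$ and the scenery $(i,j)\mapsto s(i+1,j-1)$ is $u$-initial. Fix a nonzero $a\in A_0$, and let $w_u\in C(X,A_0)\le P$ be the function with value $a$ on $E_u$ and $0$ elsewhere. Elements of $P$ have finite descriptions, from which products, inverses and equality can be computed. Hence, given $u$, we can find a word representing $w_u$ by searching through the words in a fixed finite generating set of $P$.

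The function $\sigma^k(w_u)$ has support
\[\beta^k\big(E_u\cap U\cap\beta^{-1}U\cap\dots\cap\beta^{-(k-1)}U\big).\]
The element $w_u$ is nontrivial in $H$ if and only if all these sets are nonempty. Since $X$ is compact, this happens if and only if the forward $\beta$-orbit of some point of $E_u$ stays in $U$. Such a point determines a $u$-initial scenery on which the walker never fails, together with the list $c_0,c_1,\dots$ of its moves. Conversely, every such scenery and list come from a point of this kind.

By Lemma~\ref{lem:walker}, we conclude that $w_u=1$ in $H$ if and only if $\mathsf h$ occurs in $s_u$. A solution of the word problem in $H$ would therefore decide the halting problem.
\end{proof}

\end{document}
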